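\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}

\begin{document}

\title{The rotation numbers of smooth Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avila showed that a perturbation of the rotation number produces quadratic Siegel disks with smooth, or even quasianalytic, boundary, with prescribed conformal radius and almost prescribed shape. We find the exact set of rotation numbers for which some holomorphic map achieves this, in the class $C^\infty$ and in a scale of Denjoy--Carleman classes. In the smooth case the set lies strictly between the non-Brjuno and the non-Herman numbers. It also consists exactly of the rotation numbers of analytic circle diffeomorphisms which are smoothly, but not analytically, linearizable. For maps with finitely many singular values, a stronger arithmetic condition decides the Denjoy--Carleman regularity of every Siegel disk and every Herman ring.
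\end{abstract}

\maketitle

\section{Introduction}

Following work of P\'erez-Marco \cite{PM} and of Buff and Ch\'eritat, Avila proved in \cite{A} that {\it an arbitrarily small change of the rotation number turns any proper invariant subdisk of a quadratic Siegel disk into a whole Siegel disk, up to a deformation which is small in the smooth, or even in a quasianalytic, topology}. The method was developed in \cite{ABC1,BC2,G1}, and \cite{ABC2} extends it to non-degenerate Lipschitz families. In these results the rotation number comes out of a limiting process and cannot be prescribed. The classical restriction on it is that it must violate Herman's condition \cite{Gh,Y2}.

Here we prescribe the rotation number $\alpha$ and let the map vary. Let $q_n$ be the denominators of the convergents of $\alpha$. We prove that some holomorphic map has a relatively compact Siegel disk with smooth boundary and rotation number $\alpha$ if and only if there are numbers $M_n\geq q_n$, defined for $n$ in an infinite set $I$, such that
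\[
\sum_{k\in I}\frac{\ln q_{k+1}}{M_k}<\infty
\qquad\text{and}\qquad
\frac{M_n}{\ln M_n}\sum_{k\in I,\ k>n}\frac{\ln q_{k+1}}{M_k}\longrightarrow\infty .
\]
The radius and the approximate shape can then be prescribed as in \cite{A}. Replacing $\ln M_n$ by a weight gives the exact answer in Gevrey and quasianalytic classes. Failure of Herman's condition turns out not to be sufficient. In particular, there are non-Herman numbers for which every smooth linearization of an analytic circle diffeomorphism is analytic.

Our examples are built from the vector fields $z(1+z^M)\,\partial/\partial z$, the usual models of parabolic explosion (see \cite{BC1}, and compare \cite{PM,Y1}). They are inserted by a surgery in which orbits are stopped when they reach a given set, a device used by Geyer in \cite{G3}. The examples are meromorphic functions; we do not know whether they can be taken entire.

The last section treats maps with finitely many singular values. They allow only the choice $M_n=q_n$, and the resulting condition is necessary and sufficient for each Siegel disk and each Herman ring, in each class. The closest earlier results are the estimates of \cite{BC1} and the recent proofs that the Brjuno condition is necessary \cite{G2,R}. In particular, \cite{R} bounds the terms of the Brjuno series by differences of Robin constants of nested domains, which is close to Lemma \ref{gain} below. We do not use these results. Our use of quadratic differentials goes back to Thurston and Epstein \cite{E}.

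\section{Main result}

\subsection{Siegel disks}\label{siegel}

Let $\alpha$ be irrational and $\lambda=e^{2\pi i\alpha}$. We write $D(z,t)$ for Euclidean disks, $\D_r=D(0,r)$ and $\D=\D_1$. Recall that $q_{n+2}\geq 2q_n$ and $1/(2q_{n+1})<\dist(q_n\alpha,\mathbb Z)<1/q_{n+1}$. Together with the best approximation property, this gives
\begin{equation}\label{div}
|\lambda^k-1|\geq \frac 2{q_{n+1}},\qquad |\lambda^{kq_n}-1|\geq \frac 2{q_{n+1}}\qquad(0<k<q_{n+1}).
\end{equation}
The letters $c,C$ denote positive constants which may change from line to line but do not depend on the running indices. These indices are always assumed large.

A {\it weight} is a nondecreasing function $\omega:[1,\infty)\to(0,\infty)$ such that $\omega(t)/t$ is nonincreasing and tends to $0$, and $\omega(t)/\ln t\to\infty$. A holomorphic function $\sum b_mw^m$ on an annulus $r'<|w|<r$ is {\it of class $\omega$} if $|b_m|r^m\leq e^{-c\omega(m)}$ for some $c>0$ and all large $m$. The weights $t^\theta$, $0<\theta<1$, give the Gevrey classes, and $t/(1+\ln t)$ gives a quasianalytic class. Since weights are subadditive and $o(t)$, the Wiener--L\'evy theorem for the algebras $\sum|b_m|r^me^{c\omega(|m|)}<\infty$ (with $\omega(0)=0$) applies: the class is preserved by postcomposition with a map which is holomorphic near the boundary values. So the notion does not depend on the coordinate in the target.

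If $m_j\to\infty$, $x_j>0$ and $x_j/\ln m_j\to\infty$, then
\begin{equation}\label{below}
\omega(t)=\min\{\sqrt t,\ \inf\nolimits_j x_j\max(1,t/m_j)\}
\end{equation}
is a weight with $\omega(m_j)\leq x_j$. Hence a function is smooth up to $|w|=r$ if and only if it is of class $\omega$ for some $\omega$.

We say that $\alpha\in\cT_\omega$ if there are an infinite set $I\subset\N$ and numbers $M_n\geq q_n$, $n\in I$, such that
\begin{equation}\label{cond}
\sigma_n=\sum_{k\in I,\ k\geq n}\frac{\ln q_{k+1}}{M_k}<\infty
\qquad\text{and}\qquad
\inf_{n\in I}\frac{M_n\sigma_{n+1}}{\omega(M_n)}>0 .
\end{equation}
We say that $\alpha\in\cS_\omega$ if this holds with $I=\N$ and $M_n=q_n$. Let $\cT=\bigcup_\omega\cT_\omega$ and $\cS=\bigcup_\omega\cS_\omega$. By (\ref{below}), $\cT$ is the set described in the introduction.

Let $f$ be a holomorphic map from an open subset of $\CC$ to $\CC$. A Siegel disk of $f$ is a maximal domain $\Delta=L(\D_r)$, $r<\infty$, where the {\it linearization} $L$ is univalent and satisfies $f(L(w))=L(\lambda w)$. It is {\it relatively compact} if $f$ is defined near $\overline\Delta$.

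\begin{thm}\label{main}
For every irrational $\alpha$ and every weight $\omega$, the following are equivalent.
\begin{enumerate}
\item $\alpha\in\cT_\omega$.
\item Some holomorphic map has a relatively compact Siegel disk with rotation number $\alpha$ whose linearization is of class $\omega$.
\item Let $L_0:\D_{r_0}\to\C$ be univalent with $L_0(0)=0$, $L_0'(0)=1$, and let $0<r<r_0$ and $\delta>0$. Then there are a point $p$ and a holomorphic map $f:\CC\setminus\{p\}\to\CC$ with a relatively compact Siegel disk about $0$, of rotation number $\alpha$ and conformal radius $r$, whose linearization is of class $\omega$ and is $\delta$-close to $L_0$ in $C^\infty(\overline\D_r)$.
\end{enumerate}
\end{thm}

In case (2), $L$ embeds the closed disk. Indeed, a zero of $L'$ on the boundary circle would propagate along a dense forward orbit, and $L$ would be constant. Likewise $L(w_1)=L(w_2)$ on the circle gives $L(w)\equiv L(ww_2/w_1)$, so $w_1=w_2$. Conversely, if $\partial\Delta$ is a smooth Jordan curve then $L$ is smooth up to the boundary, by the Kellogg--Warschawski theorem. So Theorem \ref{main} says in particular that {\it $\cT$ is the set of rotation numbers of relatively compact Siegel disks with smooth boundary}.

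We shall need one elementary small divisor estimate.

\begin{lemma}\label{jet}
Let $0<\delta<1$, $|\mu|=1$, and $|\mu^k-1|\geq\theta>0$ for $0<k<N$. Let $g(w)=\mu w+O(w^2)$ be holomorphic on $\D_R$, with $|g(w)-\mu w|\leq\theta\delta^2R/32$. Then there is a univalent map $\psi:\D_{(1-\delta)R}\to\D_R$ with $\psi(w)=w+O(w^2)$ and $g(\psi(w))=\psi(\mu w)+O(w^{N+1})$.
\end{lemma}

\begin{proof}
Assume $R=1$ and put $u(w)=g(w)-\mu w$. Give the polynomials $h=\sum_{k=2}^Nh_kw^k$ the norm $\sum|h_k|(1-\delta/2)^k$. We must solve $h_k=[u(w+h)]_k/(\mu^k-\mu)$ for $2\leq k\leq N$. The coefficients of $u$ are at most $\theta\delta^2/32$, and $\|w+h\|\leq1-\delta/4$ on the ball $\|h\|\leq\delta/4$. So on this ball the right side has norm at most $\delta/8$ and is $\frac12$-Lipschitz. Its fixed point satisfies $|h'|\leq\frac12$ on $\D_{1-\delta}$, and we take $\psi=w+h$.
\end{proof}

It is convenient to put the center of the Siegel disk at infinity. Let $\Omega\ni\infty$ be a domain whose complement contains a disk. Let $f:\Omega\to\CC$ satisfy $|f(z)|\leq C(1+|z|)$ and have a Siegel disk $\Delta=\ell(\D)$, with linearization
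\[
\ell(w)=\frac1w+\sum_{m\geq0}b_mw^m .
\]
Call a univalent map $\phi:\D_R\to\Omega$ {\it $n$-admissible} if $\phi(w)=\ell(w)+O(w^{q_n-1})$. Let $e^{s_n}$ be the largest radius of an $n$-admissible map. It exists by normality, and $0\leq s_{n+1}\leq s_n\leq C$.

Two remarks will be used repeatedly. Let $\phi:\D_R\to\Omega$ be univalent, with $\phi(w)\sim1/w$ and $R\asymp1$. First, if Lemma \ref{jet} applies to $\phi^{-1}f^j\phi$ with $N=q_n$, then $\phi\circ\psi$ is $n$-admissible, because the formal linearization of $f^j$ is unique. Second, by Koebe's theorem,
\begin{equation}\label{koebe}
\phi^{-1}\text{ is defined and $C/\delta$-Lipschitz on }D(\phi(w),c\delta^2)\quad\text{if }|w|\leq(1-\delta)R .
\end{equation}

The necessity of our condition follows from three properties of the sequence $s_n$. We abbreviate $q=q_n$ and $q'=q_{n+1}$.

\smallskip
(P1)\, {\it $s_n\to0$, and $|b_m|\leq e^{-(m+1)s_n}$ for $1\leq m\leq q-2$.} By the area theorem, the $m$-th coefficient of an admissible map on $\D_R$ is at most $R^{-m-1}$ for all $m\geq1$. If $\inf s_n>0$, admissible maps would converge to a univalent extension of $\ell$ with values in $\Omega$, contrary to the maximality of $\Delta$.

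\smallskip
(P2)\, {\it $s_n-s_{n+1}\leq C_0\ln q'/q$ for some $C_0\geq1$.} Let $\phi$ be $n$-admissible on $\D_R$, $R\geq1$. The function $f(\phi(w))-\phi(\lambda w)$ is holomorphic, bounded by $C$, and $O(w^{q-1})$. By the Schwarz lemma and (\ref{koebe}),
\begin{equation}\label{near}
|\phi^{-1}f\phi(w)-\lambda w|\leq Cqe^{-qt/2}\qquad\text{if }|w|\leq Re^{-t},\quad t\geq 6\ln q/q .
\end{equation}
Take $R=e^{s_n}$ and $t=12\ln q'/q$. If $t\geq s_n$ there is nothing to prove. Otherwise apply Lemma \ref{jet} on $\D_{Re^{-t}}$, with $N=q'$, $\theta=2/q'$ and $\delta=1/q$.

\smallskip
(P3)\, {\it Assume that $\ell$ is of class $\omega$ and embeds $\overline\D$ in $\Omega$. Then $s_n\geq c\,\omega(q)/q$, and}
\[
s_{n+1}\geq c\,\frac{\omega(M)}M\qquad\text{\it for every integer }M\geq\max\Big\{q,\frac{\ln q'}{s_n}\Big\}.
\]

\begin{proof}[Proof of \textup{(P3)}]
Let $\ell_M(w)=1/w+\sum_{m\leq M-2}b_mw^m$ and $\epsilon=\omega(M)/M$. Since $m\epsilon\leq\omega(m)$ for $1\leq m\leq M$, there is $c_1>0$ such that $\ell_M(e^{c_1\epsilon}w)\to\ell(w)$ in $C^2(\overline\D,\CC)$ as $M\to\infty$. So $\ell_M$ is univalent on the disk of radius $e^{c_1\epsilon}$, with values in $\Omega$. Moreover $\|\ell_M-\ell\|_{C^1(\overline\D)}\leq e^{-c\omega(M)}$. Taking $M=q$ proves the first claim.

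Let $s=s_n$, and let $\phi$ be $n$-admissible on $\D_{e^s}$. Its $m$-th coefficient is at most $e^{-ms}$. It is also at most $Ce^{-c\omega(m)}$: for $m\leq q-2$ it equals $b_m$, and for larger $m$ we use the first claim. Taking the geometric mean of the two bounds, we see that $\phi(e^{s/2}w)\to\ell(w)$ in $C^2(\overline\D,\CC)$ as $n\to\infty$. Also $|\phi-\ell|\leq e^{-c\omega(q)}=o(s)$ on $\overline\D$. Hence $\phi(\D_{e^{s/3}})$ contains the $cs$-neighborhood of $\overline\Delta$. By (\ref{near}) with $t=s/2$, the function
\[
v(z)=f^q(z)-\lambda^{-q}z
\]
is holomorphic and bounded by $C$ there. On $\overline\Delta$ we have $|v|\leq C/q'$, since $v(\ell(w))=\ell(\lambda^qw)-\lambda^{-q}\ell(w)$. Apply the three circles theorem to a disk of radius $\asymp s$, contained in $\Delta$ and tangent to $\partial\Delta$, and to the concentric disk of triple radius. Since $\ln q'/s\leq M$, we get
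\begin{equation}\label{growth}
|v(z)|\leq\frac C{q'}\,e^{CM\dist(z,\Delta)}\qquad\text{if }\dist(z,\Delta)\leq cs .
\end{equation}

Now consider the holomorphic function
\[
u(w)=f^q(\ell_M(w))-\ell_M(\lambda^qw)=v(\ell_M(w))+\lambda^{-q}\ell_M(w)-\ell_M(\lambda^qw).
\]
As $\epsilon\leq\omega(q)/q\leq Cs$, (\ref{growth}) gives $|u|\leq e^{C\omega(M)}/q'$ for $|w|\leq e^{c_2\epsilon}$, if $c_2<c_1$ is small. The same expression with $\ell$ in place of $\ell_M$ vanishes. We subtract it, and use that $|v'|\leq CM/q'$ within distance $1/M$ of $\Delta$, by (\ref{growth}). This gives $|u|\leq e^{-c\omega(M)}/q'$ on the unit circle. By the three circles theorem, the last bound persists, with a smaller $c$, for $|w|\leq e^{c_3\epsilon}$, where $c_3>0$ is small. By (\ref{koebe}) and (\ref{div}), Lemma \ref{jet} applies on this disk to $\ell_M^{-1}f^q\ell_M$, with $\mu=\lambda^q$, $N=q'$, $\theta=2/q'$ and $\delta=1/M$. Thus $s_{n+1}\geq c_3\epsilon-2/M\geq c\epsilon$.
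\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(3)\Rightarrow(2)\Rightarrow(1)$]
The first implication is trivial. Assume (2), send the center to $\infty$, rescale, and let $\Omega$ be a small neighborhood of $\overline\Delta$. By (P1) and (P3), the set $I$ of large $n$ with $s_n>s_{n+1}$ is infinite. For $n\in I$ let
\[
M_n=\Big\lceil\frac{C_0\ln q_{n+1}}{s_n-s_{n+1}}\Big\rceil .
\]
Then $M_n\geq q_n$ by (P2), and $\sigma_n\asymp s_n$ by (P1). Now (P3) with $M=M_n$ gives (\ref{cond}).
\end{proof}

\subsection{Construction of the examples}

We now prove $(1)\Rightarrow(3)$. By scaling we assume $r=1$.

\smallskip
{\it Step 1: arithmetic.} For $n\in I$, (\ref{cond}) gives
\begin{equation}\label{ratio}
\frac{\sigma_n}{\sigma_{n+1}}=1+\frac{\ln q_{n+1}}{M_n\sigma_{n+1}}\leq1+o(1)\frac{\ln q_{n+1}}{\ln q_n},
\end{equation}
and the ratio is $1$ for $n\notin I$. Multiplying, we get $\sigma_n\geq e^{-o(n)}/\ln q_n=q_n^{-o(1)}$. We may therefore remove from $I$ all indices with $\ln q_{n+1}<M_nq_n^{-1/4}$, since this changes $\sigma_n$ by $O(q_n^{-1/4})=o(\sigma_n)$. We may also round $M_n$ up to a multiple of $q_n$. Let $n_1<n_2<\cdots$ be the remaining indices, starting from a very large one. All constants below are independent of this starting point. Put
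\[
m_i=M_{n_i},\quad T_i=q_{n_i+1}^{1/10},\quad \beta_i=q_{n_i}^{-1/2},\quad t_i=\sum_{j\geq i}\frac{\ln(1+T_j)}{m_j},\quad R_i=e^{t_i}.
\]
Then $R_i$ decreases to $1$, and
\begin{equation}\label{par}
10\ln T_i\geq m_i\beta_i^{1/2}\geq m_i^{3/4},\qquad m_it_{i+1}\geq c\,\omega(m_i),\qquad m_{i+1}\geq q_{n_{i+1}}\geq T_i^{10}.
\end{equation}

{\it Step 2: the models.} Let $\rho_i=R_iT_i^{-1/m_i}\in(R_{i+1},R_i)$ and
\[
\psi_i(w)=w\big(1-(w/\rho_i)^{m_i}\big)^{-1/m_i},\qquad
g_i(z)=\lambda z\big(1+(1-\lambda^{m_i})(z/\rho_i)^{m_i}\big)^{-1/m_i}.
\]
The map $\psi_i$ is univalent on $\D_{\rho_i}$ and has nonnegative coefficients. A computation gives $\psi_i(R_{i+1})=R_i$ and $g_i(\psi_i(w))=\psi_i(\lambda w)$. Let $U_i=\D_{R_i+2\beta_i}$. Since $\beta_{i+1}\leq T_i^{-5}$, we have $U_{i+1}\subset\D_{\rho_i}$ and $|\psi_i'|\leq CT_i$ on $U_{i+1}$. Therefore
\begin{equation}\label{nest}
\psi_i(U_{i+1})\subset\D_{R_i+\beta_i/4},\qquad\psi_i(D(R_{i+1},2\beta_{i+1}))\subset D(R_i,\beta_i/4).
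\end{equation}
By (\ref{par}),
\begin{equation}\label{psi}
|\psi_i(w)-w|\leq e^{-c\omega(m_i)}\quad\text{and}\quad|\psi_i(w)|\leq R_i^{1/2}\qquad\text{if }|w|\leq R_{i+1}^{1/2}.
\end{equation}
As $m_i$ is a multiple of $q_{n_i}$, we have $|1-\lambda^{m_i}|\leq2\pi m_iT_i^{-10}$. On $U_i$ we have $|z/\rho_i|^{m_i}\leq T_ie^{2m_i\beta_i}=T_i^{1+o(1)}$. So $g_i$ is holomorphic on all of $U_i$, and
\begin{equation}\label{model}
|g_i(z)-\lambda z|\leq T_i^{-8}\qquad(z\in U_i).
\end{equation}
Finally, $g_i$ acts by a rational rotation on the finite set $X_i=\{z:(z/\rho_i)^{m_i}=-1\}$. Since $R_i-\rho_i\geq c\beta_i^{1/2}$, the closed disk $B_i=\overline D(R_i,\beta_i)$ is disjoint from $X_i$ and from $\{|z|\leq R_i^{1/2}\}$.

\smallskip
{\it Step 3: surgery.} We construct inductively univalent maps $L_i$ on $U_i$, compact sets $Z_i\supset L_i(B_i)$, and holomorphic maps
\[
f_i:(\CC\setminus Z_i)\cup L_i(U_i)\to\CC,\qquad f_i(L_i(w))=L_i(\lambda w).
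\]
Finitely many cycles of $f_i$, lying outside $Z_i\cup L_i(U_i)$, will be marked. We will have
\begin{equation}\label{comp}
L_i=H_i\circ L_0\circ\psi_1\circ\cdots\circ\psi_{i-1},
\end{equation}
with $H_i$ a homeomorphism of $\CC$ close to the identity, so the $L_i$ are uniformly bounded. We start with $L_1=L_0|U_1$, $f_1(L_1(w))=L_1(\lambda w)$, $Z_1=\CC$ and $H_1=\mathrm{id}$.

Given the data at stage $i$, take a compact set $K_i\subset\CC\setminus Z_i$ containing the marked cycles; it is further specified in Step 4. By Runge's theorem there is a rational map $F_i$ which equals $f_i$ on the marked cycles and is as close to $f_i$ as we wish, in the spherical metric, on $K_i\cup L_i(\overline\D_{R_i+3\beta_i/2})$. Let $\kappa$ be a smooth function, equal to $1$ for $|z|\leq R_i+\beta_i/3$ and to $0$ for $|z|\geq R_i+\beta_i/2$, with $|\nabla\kappa|\leq C/\beta_i$. Define $\tilde f_i=F_i$ outside $L_i(\D_{R_i+\beta_i})$, and
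\[
L_i^{-1}\tilde f_iL_i=\kappa g_i+(1-\kappa)L_i^{-1}F_iL_i\qquad\text{on }\D_{R_i+\beta_i}.
\]
By (\ref{model}), we can arrange that this last map is $T_i^{-7}$-close to the rotation in $C^1$, and that
\begin{equation}\label{change}
\tilde f_i\text{ is $T_i^{-5}$-close to $f_i$ on }K_i\cup L_i(\D_{R_i+\beta_i}).
\end{equation}
The map $\tilde f_i$ is quasiregular, and holomorphic outside the collar $L_i(\{\beta_i/3\leq|z|-R_i\leq\beta_i/2\})$. Any $q_{n_i}$ consecutive points of a rotation orbit are $C\beta_i^2$-dense in their circle. Hence an orbit of $\tilde f_i$ which meets the collar enters $L_i(B_i)$ in fewer than $q_{n_i}$ further steps.

At a point whose orbit first enters $L_i(B_i)$ at time $k\geq0$, pull back the standard conformal structure by $\tilde f_i^{\,k}$. At all other points keep the standard structure. The result is invariant outside $L_i(B_i)$ and has dilatation at most $1+T_i^{-6}$. It is standard on $L_i\psi_i(U_{i+1})$, which is invariant and misses the collar by (\ref{nest}). Let $\Theta_i$ be the quasiconformal map which straightens it and fixes $0,1,\infty$. It is $T_i^{-5}$-close to the identity in the spherical metric. Put
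\[
f_{i+1}=\Theta_i\tilde f_i\Theta_i^{-1},\quad L_{i+1}=\Theta_iL_i\psi_i,\quad Z_{i+1}=\Theta_iL_i(B_i),\quad H_{i+1}=\Theta_iH_i .
\]
Mark the images under $\Theta_i$ of $L_i(X_i)$ and of the old marked cycles. They lie outside $Z_{i+1}$, and also outside $L_{i+1}(U_{i+1})$, where $0$ is the only periodic point. By (\ref{nest}), $Z_{i+1}\supset L_{i+1}(B_{i+1})$. This completes the induction.

\smallskip
{\it Step 4: the limit.} The $H_i$ converge to a quasiconformal homeomorphism $H$, and $HH_i^{-1}$ is $CT_i^{-5}$-close to the identity. By (\ref{comp}), (\ref{nest}) and the Schwarz lemma, the sets $H_i^{-1}(Z_i)$ decrease to the point $p_0=L_0(R_1)$. They do not depend on the choices made in Step 3. We choose the $K_i$ so that the sets $H_i^{-1}(K_i)$ increase and their interiors exhaust $\CC\setminus\{p_0\}$, and so that $K_{i+1}\supset\Theta_iL_i(\{|w|\leq R_i^{1/2}\})$.

By (\ref{change}), $f_{i+1}H_{i+1}=\Theta_i\tilde f_iH_i$ is $2T_i^{-5}$-close to $f_iH_i$ on $H_i^{-1}(K_i\cup L_i(\D_{R_i}))$. So the $f_i$ converge to a holomorphic map $f$ on $\CC\setminus\{p\}$, where $p=H(p_0)$. Moreover
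\begin{equation}\label{limit}
|f(HH_i^{-1}L_i(w))-L_i(\lambda w)|\leq CT_i^{-5}\qquad(|w|\leq R_i^{1/2}),
\end{equation}
and the points of $HH_i^{-1}L_i(X_i)$ are periodic for $f$.

The map $L_i$ is $C/\beta_i$-Lipschitz on $\D_{R_i}$. So (\ref{psi}) gives
\begin{equation}\label{cauchy}
|L_{i+1}-L_i|\leq e^{-c\omega(m_i)}+CT_i^{-5}\qquad\text{on }\D_{1+1/m_i}.
\end{equation}
The right side decays faster than any power of $m_i$. Hence the $L_i$ converge in $C^\infty(\overline\D)$ to a map $L$, which is as close to $L_0$ as we wish if $n_1$ is large. By (\ref{psi}), $L(\overline\D)\subset HL_0(\{|w|\leq R_1^{1/2}\})$, so $p\notin L(\overline\D)$. Clearly $f(L(w))=L(\lambda w)$.

The areas of the $L_i(U_i)$ are bounded and $\rho_i\to1$. So some radial segment joining $|w|=1$ to $|w|=\rho_i$ has an $L_i$-image of length $o(1)$. As $R_i-\rho_i\geq1/m_i$, Koebe's theorem gives the same for the nearest such segment ending in $X_i$. Thus periodic points of $f$ accumulate on $L(\partial\D)$, and $L(\D)$ is the whole Siegel disk.

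\smallskip
{\it Step 5: regularity.} Write $L=\sum b_mw^m$. By (\ref{limit}) and Koebe's theorem, $L_i^{-1}fL_i$ is $T_i^{-4}$-close to the rotation for $|w|\leq R_i^{1/3}$. Apply Lemma \ref{jet} with $N=q_{n_i}$, $\theta=2/N$ and $\delta=1/N$. The bounded map $L_i\circ\psi$ has the same $N$-jet as $L(\tau w)$, where $\tau=L_i'(0)/L'(0)=1+O(1/N)$ by (\ref{cauchy}). Hence
\begin{equation}\label{coef}
|b_m|\leq Ce^{-mt_i/3}\qquad(m\leq q_{n_i}).
\end{equation}

Now let $i\geq2$ and $q_{n_i}\leq m\leq q_{n_{i+1}}$. Since $m\geq m_{i-1}$, (\ref{par}) gives $mt_i\geq c\,\omega(m)$. If $m\geq m_i$, or if $t_{i+1}\geq t_i/2$, then also $mt_{i+1}\geq c\,\omega(m)$, and (\ref{coef}) at stage $i+1$ gives $|b_m|\leq Ce^{-c\omega(m)}$. In the remaining case,
\[
\ln(1+T_i)=m_i(t_i-t_{i+1})\geq m_it_{i+1}\geq c\,\omega(m_i).
\]
Then $|L-L_i|\leq Ce^{-c\omega(m_i)}$ on $\D$ by (\ref{cauchy}), so $|b_m|\leq Ce^{-mt_i}+Ce^{-c\omega(m_i)}\leq Ce^{-c\omega(m)}$.

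Thus $L$ is of class $\omega$. A linear conjugacy close to the identity makes $L'(0)=1$, so that the conformal radius is exactly $1$. This completes the proof of Theorem \ref{main}.\qed

\begin{rem}
Every non-Brjuno number belongs to $\cT$. Indeed, the terms of the divergent series $\sum\ln q_{n+1}/q_n$ can be decreased so that it converges, with tails $\sigma_{n+1}\geq1/n$.

To separate the other conditions, define the partial quotients for large $n$ by
\[
a_{n+1}=\lceil\exp(A_nq_n/\ln q_n)\rceil,\qquad\text{where }1\leq A_n\leq(n+1)!\,.
\]
The $n$-th term and the $n$-th tail of the Brjuno series are both asymptotic to $A_n/\ln q_n$. So $\alpha$ is a Brjuno number. It is not a Herman number \cite{Y2}, since eventually $a_{n+1}\geq e^{a_n}$. We have
\[
\alpha\in\cS\iff A_{n+1}/A_n\to\infty,\qquad\qquad\alpha\in\cT\iff A_n^{1/n}\to\infty .
\]
The first equivalence is immediate. If $A_n^{1/n}\to\infty$, choose $1\leq A_n'\leq A_n$ with $A'_{n+1}/A'_n\to\infty$, and take $M_n=q_nA_n/A_n'$. Conversely, if $\alpha\in\cT$, then $y_n=\sigma_n\ln q_n\leq CA_n$ satisfies $y_{n+1}/y_n\to\infty$ by (\ref{ratio}).
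\end{rem}

\subsection{Circle diffeomorphisms}

The last theorem of \cite{A} provides analytic circle diffeomorphisms which are smoothly but not analytically linearizable. The correspondence of Ghys \cite{Gh} now identifies the rotation numbers of such maps.

\begin{cor}
There is an analytic circle diffeomorphism with rotation number $\alpha$ which is smoothly but not analytically conjugate to a rotation if and only if $\alpha\in\cT$.
\end{cor}

\begin{proof}
Let $\alpha\in\cT$, and let $f$ and $\Delta$ be given by Theorem \ref{main}. Conjugating $f$ by a Riemann map of $\CC\setminus\overline\Delta$ and reflecting, we obtain an analytic circle diffeomorphism which is smoothly conjugate to the rotation. An analytic conjugacy would give an $f$-invariant Jordan domain containing $\overline\Delta$, which is impossible.

Conversely, let $h$ be a smooth, non-analytic conjugacy between the rotation and an analytic diffeomorphism $g$. Weld $\overline\D$ to $\CC\setminus\D$ by $h$. The seam is a smooth curve, because $h$ extends to a diffeomorphism of $\overline\D$ whose Beltrami coefficient is flat on the circle. The rotation inside and $g$ outside define a holomorphic map near the closure of the inner disk. If its Siegel disk were larger than the inner disk, $h$ would extend holomorphically to an outer annulus, and would be analytic by reflection. Hence $\alpha\in\cT$.
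\end{proof}

\section{Maps of finite type and Herman rings}

A map is {\it of finite type} if it is rational of degree at least $2$, or is a transcendental meromorphic function on $\C$ or $\C^*$ with finitely many singular values. This includes all the families mentioned in \cite{A}. Let $\Delta$ be a periodic Siegel disk or Herman ring of such a map, and let $\Gamma$ be a component of $\partial\Delta$. Let $L$ linearize the return map on $\Delta$, with $\Gamma$ corresponding to the outer circle $|w|=1$, and let $\alpha$ be the rotation number. We use a M\"obius coordinate in which $\infty\in\Delta$.

\begin{thm}\label{ft}
The map $L$ is of class $\omega$ if and only if $\alpha\in\cS_\omega$. In that case $\Gamma$ is a smooth Jordan curve which contains no essential singularity.
\end{thm}

Since $\cS_\omega=-\cS_\omega$, the two sides of a Herman ring belong to the same classes. Each $\cS_\omega$ is dense: with $\epsilon_n=\omega(q_n)/q_n$, it contains every $\alpha$ with $a_{n+1}=\lceil\exp(q_n(\epsilon_{n-1}-\epsilon_n))\rceil$ for large $n$. For $\alpha\in\cT_\omega\setminus\cS_\omega$, the maps of Theorem \ref{main}(3) must have infinitely many singular values.

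\subsection{Reduction to a Siegel disk}

Let $F:W\to\CC$ be the iterate which fixes $\Delta$, with removable singularities filled in. The set $\CC\setminus W$ is compact and countable. There is a finite set $S\ni F(\infty)$ outside which $F$ is a covering. Call a small round disk $\cD$ {\it good} if it contains no point of $S$, except possibly its center. On each component $T$ of $F^{-1}(\cD)$, the map $F$ is conformally equivalent to $\zeta^k$ on $\D$ or to $e^\zeta$ on the left half-plane. As $\cD$ is small, $T$ misses one of two fixed disks in $\Delta$. So Koebe's theorem holds for $T$ in the spherical metric, with uniform constants.

Fix $r_1<r_2<r_3<r_4<1$ with $|L^{-1}(\infty)|<r_1$, such that $\gamma=L(\{|w|=r_2\})$ avoids $S$. Let $A=L(\{r_1<|w|<r_3\})$. Let $V$ and $V^*$ be the bounded Jordan domains enclosed by $\gamma$ and by $L(\{|w|=r_1\})$; both contain $\Gamma$. Glue $\D_{r_3}$ to $V^*$ by means of $L$, and uniformize the resulting sphere. We obtain a univalent map $\Phi:V^*\to\C$ such that $\Phi\circ L$ extends to a univalent map $\ell$ on $\D$, with $\ell(w)\sim1/w$. It is of class $\omega$ if and only if $L$ is. The compact set $\C\setminus\ell(\D)$ lies in $\Phi(V\setminus\overline A)$. Put
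\[
V_j=\{x:\ x,F(x),\dots,F^j(x)\text{ are defined and lie in }V\}.
\]
Let $\Omega_j$ be the component of $\ell(\D)\cup\Phi(V_j)$ containing $\infty$, and let $E_j=\CC\setminus\Omega_j$. The set $E_1$ has nonempty interior. Otherwise $F$ would be bounded on $V\cap W$, hence holomorphic on $V$ with $F(V)\subset V$, whereas $\Gamma$ lies in the Julia set.

The map $\Phi F\Phi^{-1}$ and the rotation on $\ell(\D)$ define a map $f$ on $\Omega=\Omega_1$, with $f(\Omega_{j+1})\subset\Omega_j$. Its Siegel disk is $\ell(\D)$, again because $\Gamma$ lies in the Julia set. We are in the setting of \S\ref{siegel}, and we shall prove one more property.

\smallskip
(P4)\, $s_n-s_{n+1}\geq(c\ln q_{n+1}-C\ln q_n)/q_n$.

\begin{proof}[Proof of Theorem \ref{ft}, assuming \textup{(P4)}]
Let $\sigma_n=\sum_{k\geq n}\ln q_{k+1}/q_k$. Summing (P2) and (P4), we find that $\sigma_n$ is finite and
\[
c\sigma_n-C\ln q_n/q_n\leq s_n\leq C\sigma_n .
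\]
If $\alpha\in\cS_\omega$, this gives $s_{n+1}\geq c\,\omega(q_n)/q_n$. By (P1), $|b_{m-1}|\leq e^{-ms_{n+1}}\leq e^{-c\omega(m)}$ for $q_n\leq m<q_{n+1}$. So $L$ is of class $\omega$.

Conversely, let $L$ be of class $\omega$. Suppose that $|w|=1$ and $L(w)\notin W$. As $t\to1$, the path $L(tw)$ then stays in a component $T$, of exponential type, over a good disk centered at $L(\lambda w)$. If $L'(\lambda w)\neq0$, the path is at hyperbolic distance $\ln|\ln(1-t)|+O(1)$ from a base point of $T$. By Koebe's theorem its distance to $\partial T$ is at least $c|\ln(1-t)|^{-C}$, whereas $|L(tw)-L(w)|=O(1-t)$. So $L'(\lambda w)=0$. It follows that zeros of $L'$ on the circle always propagate forward. Hence there are none, and $\Gamma\subset W$.

As before, $\ell$ now embeds $\overline\D$ in $\Omega$. By (P4) and the first claim of (P3), $s_n\geq c\ln q_{n+1}/q_n$. So (P3) applies with $M\asymp q_n$, and $C\sigma_{n+1}\geq s_{n+1}\geq c\,\omega(q_n)/q_n$.
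\end{proof}

To prove (P4) we compare both $s_n$ and $s_{n+1}$ with a logarithmic capacity. From now on $q=q_n$, $q'=q_{n+1}$ and $N=q^{10}$.

\subsection{Capacity}

\begin{lemma}
The sets $E_j$, $j\geq1$, are uniformly perfect, with a constant independent of $j$.
\end{lemma}

\begin{proof}
They are uniformly bounded and contain $E_1$. So it is enough to exclude that $\xi\in E_j$ and $\{\eta^2t<|z-\xi|<t\}\subset\Omega_j$, where $\eta$ and $t$ are smaller than suitable constants. Let $D=\overline D(\xi,\eta t)$ and $h_k=F^k\circ\Phi^{-1}$. For $k\leq j$, the map $h_k$ sends the annulus into $V$, so $h_k(\partial D)$ has diameter at most $C\eta$.

Suppose that $k<j$ and $h_k$ is holomorphic and finite on $D$, as it is for $k=0$. The curve $h_{k+1}(\partial D)$ lies in a good disk $\cD\subset\C$, so $h_k(\partial D)$ lies in a component $T$ of $F^{-1}(\cD)$. The complement of $T$ is connected and has diameter at least $c$. Hence $h_k(D)\subset T$, and $h_{k+1}$ is holomorphic and finite on $D$. Since $V$ is a Jordan domain, we conclude that $h_k(D)\subset V$ for all $k\leq j$. Thus $D\subset\Omega_j$, a contradiction.
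\end{proof}

Let $G_j$ be the Green function of $\Omega_j$ with pole at $\infty$, extended by $0$. We use the following standard consequences of uniform perfectness \cite{BP,Po}, with constants independent of $j$.
\begin{enumerate}
\item[(a)] $\capa(E_j\cap\overline D(\xi,t))\geq ct$ for $\xi\in E_j$ and $t\leq1$.
\item[(b)] On bounded sets the hyperbolic density of $\Omega_j$ is comparable to $1/\dist(z,E_j)$. Every noncontractible loop in $\Omega_j$ has hyperbolic length at least $c$.
\item[(c)] $G_j(z)\leq C\dist(z,E_j)^c$.
\end{enumerate}
Here (c) follows from (a), which gives $\sup_{D(\xi,t)}G_j\leq(1-c)\sup_{D(\xi,2t)}G_j$.

\begin{lemma}\label{cap}
$s_n\geq-\ln\capa E_N-C\ln q/q$.
\end{lemma}

\begin{proof}
Let $\pi_j:\D\to\Omega_j$ be the universal covering with $\pi_j(w)\sim1/(\rho_jw)$, $\rho_j>0$. The $\rho_j$ are nonincreasing and lie in $[1,C]$. So there is $j\leq N-q$ with $\rho_{j+q}/\rho_j\geq1-Cq^{-9}$. For $0\leq k\leq q$, the map $f^k:\Omega_{j+q}\to\Omega_j$ lifts to $h_k:(\D,0)\to(\D,0)$, with $h_k'(0)=\lambda^k\rho_{j+q}/\rho_j$. The function $1-h_k(w)/(\lambda^kw)$ has nonnegative real part, so $|h_k(w)-\lambda^kw|\leq Cq^{-9}/(1-|w|)$. With $\pi=\pi_j$ and $g_k=h_k\circ h_0^{-1}$, we obtain
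\begin{equation}\label{lift}
\pi\circ g_k=f^k\circ\pi,\qquad|g_k(w)-\lambda^kw|\leq Cq^{-6}\qquad(|w|<1-q^{-3}).
\end{equation}

We claim that $\pi$ is injective on $\D_{1-C_1/q}$ for some constant $C_1\geq1$. We may assume that $\Omega_j$ is not simply connected. Let $\Lambda$ be a shortest nontrivial geodesic loop based at $\infty$, of length $2d\geq c$. Then $\pi$ is injective on the hyperbolic disk of radius $d$ about $0$, say $\D_{1-x}$, and $\Lambda$ is a Jordan curve. Let $[0,a]$ and $[0,a^*]$ be the lifts of $\Lambda$ and of its reverse, and let $\theta$ be the angle between them. Their hyperbolic midpoints are distinct and have the same image, so $x\leq C\theta$ by (b). It remains to exclude the case $x\geq1/q$, $\theta>20/q$.

In that case $1-|a|\geq cq^{-2}$. For $k=q_{n-1}$, the rotation $\lambda^k$ has angle between $3/q$ and $7/q$ in absolute value. By (\ref{lift}), the geodesic loop $\Lambda'$ homotopic to $f^k(\Lambda)$ has lifts $[0,g_k(a)]$ and $[0,g_k(a^*)]$. So it has length $2d+o(1)$, and its two directions at $\infty$ separate those of $\Lambda$. By minimality of $d$, it does not pass through $\infty$ in between. Therefore it crosses $\Lambda$ at another point.

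Lifting from this point, we get two crossing geodesic segments, of lengths $2d$ and $2d+o(1)$. Their four endpoints lie in $\pi^{-1}(\infty)$, and so have mutual distances at least $2d$. By the triangle inequality, each of the four pieces has length $d+o(1)$. Two of them meet at a non-obtuse angle, so $\cosh2d\leq\cosh^2(d+o(1))$. This is impossible for $d\geq c$, and the claim follows.

By (\ref{lift}), Lemma \ref{jet} now applies to $g_1$, with jets of order $q$, $\theta=2/q$ and $\delta=1/q$. Using $\phi(w)=\pi(w/\rho_j)$, we get $s_n\geq\ln\rho_j-C/q$.

It remains to compare $\rho_j$ with the capacity. Take $q$ equally spaced points $w_k$ on the circle $|w|=1-2C_1/q$, and put $z_k=\pi(w_k)$ and $\delta_k=\dist(z_k,E_j)$. By Koebe's theorem and (b), $cq^{-2}\leq\delta_k\leq C$ and the disks $D(z_k,c\delta_k)$ are disjoint. Counting each dyadic size separately, we see that no point lies in more than $C\ln q$ of the disks $D_k=D(z_k,4\delta_k)$.

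Let $\nu$ be the equilibrium measure of $E_j$. On $D_k$ write $G_j=u-v$, where $u$ is harmonic and $v\geq0$ is the Green potential of $\nu|D_k$. On $E'=E_j\cap\overline D(z_k,2\delta_k)$ we have $v=u\geq cG_j(z_k)$, by Harnack's inequality. By (a), the equilibrium measure of $E'$ has Green potential at most $C$ in $D_k$. Integrating $v$ against it gives $G_j(z_k)\leq C\nu(D_k)$. Hence $\sum_kG_j(z_k)\leq C\ln q$.

By Harnack's inequality again, the mean of $G_j\circ\pi$ on our circle is at most $C\ln q/q$. The function $G_j(\pi(w))+\ln|w|$ is harmonic inside, and equals $-\ln\rho_j-\ln\capa E_j$ at $0$. Since $E_j\subset E_N$, the lemma follows.
\end{proof}

\subsection{An almost invariant quadratic differential}

\begin{lemma}\label{gain}
There is a constant $K$ such that, if $q'\geq q^K$, then
\[
-\ln\capa E_N\geq s_{n+1}+\frac{c\min\{q,\ln q'\}-C\ln q}q .
\]
\end{lemma}

Together with Lemma \ref{cap}, this gives $s_n-s_{n+1}\geq(c\min\{q,\ln q'\}-C\ln q)/q$, an inequality which is trivial for $q'<q^K$ once $C$ is increased. Since $s_n\to0$, the minimum equals $\ln q'$ for large $n$. This is (P4).

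\begin{proof}
No constant below depends on $K$, which is chosen last. Let $\phi$ be $(n+1)$-admissible with radius $e^{s_{n+1}}$, and let $R=e^{s_{n+1}}q^{-13/q}$. By (\ref{near}) at level $n+1$, the map $g=\phi^{-1}f\phi$ is $C(q')^{-5}$-close to the rotation on $\D_{Re^{1/q}}$. In particular $\phi(\D_{Re^{1/(2q)}})\subset\Omega_N$, and so
\begin{equation}\label{gap}
\dist(E_N,\phi(\D_R))\geq cq^{-2}.
\end{equation}
As $n\to\infty$, $\phi$ tends to $\ell$ locally uniformly on $\D$. Hence $Y=\Phi^{-1}(\C\setminus\phi(\D_{r_4}))$ lies in a fixed compact subset of $V\setminus\overline A$. The map $\chi=\Phi^{-1}\phi$ is defined for $r_4\leq|w|\leq Re^{1/q}$, with $c/q\leq|\chi'|\leq Cq$, and it conjugates $g$ to $F$ near $|w|=R$.

\smallskip
{\it Step 1: construction.} Let $\kappa$ be a smooth radial function, equal to $1$ for $|w|\leq Re^{-1/q}$ and to $0$ for $|w|\geq R$, with $C^2$ norm at most $Cq^2$. Let $d=\#S+3$. For $u\in\C^d$ put
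\[
\theta(w)=w^{-2}\sum_{k=1}^du_k(R/w)^{kq},\qquad
h(\chi(w))\,\chi'(w)^2\,\overline{\chi'(w)}=\theta(w)\,\bar\partial\kappa(w),
\]
with $h=0$ elsewhere. Let $Q=\mathcal Ch$ be the Cauchy transform of $h$, so that $\bar\partial Q=h$. Two linear conditions on $u$ ensure that $Q(x)=O(|x|^{-3})$. Then $Q$ is integrable, and so is
\[
F_*Q(x)=\sum_{F(y)=x}\frac{Q(y)}{F'(y)^2}.
\]
Outside $S$ we have $\bar\partial F_*Q=F_*h$, where $F_*h(x)=\sum h(y)/(F'(y)^2\overline{F'(y)})$. So $F_*Q-Q-\mathcal C(F_*h-h)$ is a rational function which vanishes at $\infty$ and has at most simple poles, all in $S$. At most $\#S$ further linear conditions make it vanish. Fix a solution $u$ of all these conditions with $\max|u_k|=1$. Then $Q$ is $q^C$-Lipschitz, and $|Q(x)|\leq q^C(1+|x|)^{-3}$.

The rotation multiplies the $k$-th term of the form $\theta\,\bar\partial\kappa\,dw^2d\bar w$ by $\lambda^{\pm kq}=1+O(1/q')$. Near the support of this form, $g$ is $C/q'$-close to the rotation in $C^1$. Therefore $|F_*h-h|\leq q^C/q'$, and the same bound holds for $|F_*Q-Q|$. The function $F_*Q-Q$ is holomorphic and integrable outside a fixed disk, so the maximum principle for $x^3(F_*Q-Q)$ gives $\int|F_*Q-Q|\leq q^C/q'$.

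Let $\mu(X)=\int_X|Q|$. Since $\int_{\C\setminus X}|F_*Q|\leq\mu(\C\setminus F^{-1}X)$, we obtain for every Borel set $X$
\begin{equation}\label{mass}
\mu(F^{-1}X)\leq\mu(X)+q^C/q'.
\end{equation}

{\it Step 2: $|Q(y)|\leq q^C(q')^{-1/4}$ for $y\in V\cap\partial V_1$.} Such a point is at distance at least $c$ from $A$. Let $S'$ be the spherical $1/q'$-neighborhood of $S$. Since $A\subset F^{-1}A$, (\ref{mass}) gives
\begin{equation}\label{small}
\mu(F^{-1}A\setminus A)+\mu(F^{-1}S')\leq q^C/q'.
\end{equation}
Write $l=\ln q'$, and let $t\leq l^{-C}$. Take $x\in D(y,t)\cap W$ with $F(x)\notin A\cup S'$. Then $F(x)$ lies in the concentric half $\frac12\cD$ of a good disk $\cD$ which has radius at least $c$, misses $\gamma$, and is centered either at a point of $S$ or at $F(x)$. The component $T\ni x$ of $F^{-1}(\cD)$ does not contain $y$. In the models $\zeta^k$ and $e^\zeta$ one sees that $T$ contains a point $x'$, at hyperbolic distance at most $\ln l+C$ from $x$, with $F(x')\in\partial(\frac12\cD)$.

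Let $\rho=\dist(x',\partial T)$. By Koebe's theorem $\rho\leq l^Ct$ and $|x-x'|\leq l^C\rho$, and the spherical derivative of $F$ at $x'$ is comparable to $1/\rho$. Continue the inverse branch of $F$ from $F(x')$ to $\gamma$, along a bounded chain of disks of fixed size avoiding $S$. We find a disk of radius $c\rho$ in $F^{-1}(A)\cap D(x,l^C\rho)$. The Vitali covering lemma now gives
\[
\area\big(D(y,t)\setminus F^{-1}S'\big)\leq l^C\area\big(D(y,l^Ct)\cap F^{-1}A\big).
\]
Take $t=|Q(y)|(ql)^{-C}$, with $C$ so large that the larger disk misses $A$ and $|Q|\geq|Q(y)|/2$ on it. Then (\ref{small}) gives $|Q(y)|^3\leq(ql)^C/q'$, which proves the bound.

\smallskip
{\it Step 3: a holomorphic function which is small on $E_N$.} Define $P$ on $Y$ by
\[
P(\chi(w))=Q(\chi(w))-\kappa(w)\theta(w)/\chi'(w)^2\qquad(r_4\leq|w|\leq R),
\]
and $P=Q$ elsewhere. Then $P$ is holomorphic and $|P|\leq e^{Cq}$. Let $\epsilon$ be the larger of $e^{-q}$ and $\max_{E_N}|P\circ\Phi^{-1}|$. Since $\Omega_N\supset\ell(\D)$, we have $G_N\geq c$ on $\Phi(\partial Y)$. The maximum principle gives
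\begin{equation}\label{bw}
\ln|P|\leq\ln\epsilon+Cq\,G_N\circ\Phi\qquad\text{on }Y.
\end{equation}

We claim that $\epsilon\leq\max\{e^{-q},q^C(q')^{-1/4}\}$. Assume $\epsilon>e^{-q}$, and take $x_0\in\Phi^{-1}(\partial E_N)\subset\partial V_N$ with $|P(x_0)|=\epsilon$. By (\ref{bw}) and (c), $|P|\leq2\epsilon$ on $D(x_0,q^{-C})$. By Cauchy's estimate and (\ref{gap}), there is $\delta=q^{-C}$ such that $|Q|=|P|\geq\epsilon/2$ on $D(x_0,\delta)\subset V$.

Let $D_j=D(x_0,\delta(1-j/(2N)))$, and let $j\in[1,N]$ be the first index with $D_j\not\subset V_j$. The connected set $F^{j-1}(D_j)\subset V$ meets $V_1$ without being contained in it. So there is $x_1\in D_j$ with $y=F^{j-1}(x_1)\in V\cap\partial V_1$. Let $t=(q')^{-1/4}$, which is less than $\delta/(4N)$ if $K$ is large. The map $F^{j-1}$ is bounded on $D_{j-1}\supset D(x_1,\delta/(2N))$. Hence it sends $D(x_1,t)$ into $D(y,q^Ct)$, where $|Q|\leq q^Ct$ by Step 2. Applying (\ref{mass}) $j-1$ times, we get $\epsilon t^2\leq q^Ct^3+q^C/q'$. The claim follows.

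\smallskip
{\it Step 4: conclusion.} Let $B\geq1$. Choose a radius in $[B,2B]$ at distance at least $B/(2d)$ from the moduli of the nonzero roots of the polynomial $\sum u_k\zeta^k$. On the circle of this radius, the modulus of the polynomial varies by a bounded factor and has maximum at least $B$. So it is at least $cB$ on the whole circle. Take $B=q^C$ with $C$ large, and $\zeta=(R/w)^q$. We obtain a radius $R_*\in[Rq^{-C/q},Re^{-1/q}]$ such that $|P(\chi(w))|\geq1$ for $|w|=R_*$.

By (\ref{bw}), $G_N(\phi(w))\geq\ln(1/\epsilon)/(Cq)$ on that circle. The function $G_N(\phi(w))+\ln|w|$ is harmonic on $\D_R$ and equals $-\ln\capa E_N$ at $0$. Thus
\[
-\ln\capa E_N\geq\ln R_*+\frac{\ln(1/\epsilon)}{Cq},
\]
and the bound on $\epsilon$ from Step 3 finishes the proof.
\end{proof}

\end{document}
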